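# Clean models for rank one ramification in large characteristic

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $\chi$ be a character of the fundamental group of the complement of a simple normal crossing divisor in a smooth variety of dimension $d$ and characteristic $p$. For $d=2$, Kato showed that the ramification of $\chi$ becomes clean after blowing up the boundary. The same has been expected in all dimensions. We prove it for every $d$, provided that $p$ exceeds an explicit constant depending only on $d$. There is no restriction on the variety, or on the order or conductor of $\chi$. As an application, Kato's Chern class formula for the Euler characteristic becomes available for all rank one sheaves in large characteristic.

## Notations

Unless stated otherwise, $k$ is algebraically closed of characteristic $p>0$. SNCD means simple normal crossing divisor.

We fix $N\ge 1$ and $\mathbb Q$-linearly independent real numbers
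$$\lambda_i\in\big[L^{7^{N+1-i}},\,2L^{7^{N+1-i}}\big]\qquad (1\le i\le N+1,\ L=100^N).$$
Thus $\lambda_i\ge\lambda_{i+1}^6$ and $\lambda_{N+1}\ge100^N$. In §§1–4 we assume $p>\lambda_1^2$, which holds if $p>10^{10^{N+1}}$.

For a family $w$ of at most $N$ non-negative numbers, arranged as $w_{(1)}\ge w_{(2)}\ge\cdots$, we put
$$A(w)=\sum_i\lambda_iw_{(i)}.$$
The function $A$ is convex and increasing in each argument. If $w$ is rational, then $A(w)$ determines its non-zero members up to order.

Witt vectors are written $a=(a_{m-1},\dots,a_0)$ as in [Maj], and $\varphi$ raises each entry to the $p$-th power. The Hasse derivatives are denoted by $\partial^\alpha$.

## Introduction

The wild ramification of a character on a curve is measured by finitely many integers, the Swan conductors. In higher dimension, Brylinski [Bry] and Kato [Ka1] defined a conductor at each generic point of the boundary. Majumder [Maj] (see also [KM]) has described the resulting global filtration, in all cohomological degrees, by a filtered de Rham–Witt complex. This describes the classes whose ramification is bounded by a given divisor. It does not say whether the boundary can be chosen so that its generic points account for all the ramification of a given class. The goal of this paper is to answer that question for characters in large characteristic.

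### Clean ramification

Let $X$ be a smooth variety over a perfect field, $D$ an SNCD, $U=X\setminus D$ and $\chi\in H^1(U,\mathbb Q/\mathbb Z)$. Let $R_\chi$ be the Swan divisor. Kato's refined Swan conductor is a section of $\Omega^1_X(\log D)(R_\chi)$ on the support of $R_\chi$. One calls $\chi$ *clean* at a point if that point is outside this support or the section does not vanish there.

Cleanness is the hypothesis under which Kato [Ka2] constructs the logarithmic characteristic cycle, and under which the Euler characteristic is computed by Chern classes [AS1]. See [Ya] for related results on the non-logarithmic cycle. Kato proved that a character on a surface becomes clean after point blow-ups [Ka2, 4.1]. Abbes and Saito [AS2, 1.14] formulate the expectation that clean models always exist, and record only Kato's case as known. Our main result is the following.

**Theorem 1** (§4.2). *Let $k$ be perfect of characteristic $p>10^{10^{3d+2}}$. Let $X$ be a smooth $k$-variety of dimension $d$, let $D$ be an SNCD, and let $\chi\in H^1(X\setminus D,\mathbb Q/\mathbb Z)$. There is a projective birational morphism $f\colon Y\to X$ such that:*

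1. *$Y$ is smooth and $E=f^{-1}(D)_{\rm red}$ is an SNCD;*
2. *$f$ is an isomorphism over the locus where $\chi$ is clean, in particular over $X\setminus D$;*
3. *$\chi$ is clean on $(Y,E)$.*

The hypothesis on $p$ does not make the problem tame, since the covering defined by a wild $\chi$ has degree divisible by $p$. Nor is the problem one of principalizing a fixed ideal, because blowing up creates new non-clean points. For example, the Artin–Schreier class of $y/t^p$ is clean on $\mathbb A^3$, but not on the blow-up along $t=y-z^2=0$.

We do not treat small $p$ or sheaves of higher rank, and we do not claim that $f$ is a composite of blow-ups with smooth centres.

### Weighted centres

At a non-clean point we consider the monomial valuations along which the Swan conductor falls short of its expected value by at least $1$. Among them we minimize the sum $A$ of the weights. The main technical result, Theorem 2.4, says that a valuation which is monomial at a generization of the point, but not at the point itself, can be replaced by a cheaper monomial one. It follows that the minimizer is unique and that its weighted blow-up is a strict improvement.

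Resolution by weighted blow-ups in characteristic zero is due to Abramovich–Temkin–Włodarczyk [ATW] and McQuillan [McQ]. We use Włodarczyk's presentation of them by torus actions [Wł]. Degeneration to the weighted normal cone is used to prove improvement in [AQS] and [Bra]. Our invariant is a variant of Varchenko's Newton distance [Va], in the spirit of Kempf [Ke]. Lemma 2.2 adapts the Frobenius roots used for test ideals [BMS], and the ideal of §4.2 is a torific ideal in the sense of [AdJ]. The analogous problem for a function modulo $p$-th powers was solved on surfaces by Giraud [Gi].

A proof of resolution of singularities for $p$ large relative to the dimension is sketched in [JS]. We do not use it. We need a principalization theorem for ideals, which we prove alongside the case of characters, and for which we claim no priority.

### Applications

First, one need not assume that a good compactification exists.

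**Corollary 2** (§5). *Let $k$ be algebraically closed with $p>10^{10^{6d+5}}$. Let $U$ be a smooth quasi-projective variety of dimension $d$, and let $\chi\in H^1(U,\mathbb Q/\mathbb Z)$. Then $U=Y\setminus E$ for a smooth projective $Y$ and an SNCD $E$ along which $\chi$ is clean.*

Second, the Grothendieck–Ogg–Shafarevich formula in Kato's form applies to every rank one sheaf.

**Corollary 3** (§5). *Let $k$ and $U$ be as in Corollary 2. Let $\mathcal F$ be a rank one local system on $U$ over a finite field of characteristic $\ne p$. There is a compactification $(Y,E)$ as above on which the Swan divisor $R$ of $\mathcal F$ satisfies*
$$\chi_c(U,\mathcal F)=(-1)^d\deg c_d\big(\Omega^1_Y(\log E)(R)\big).$$

### Organization of the paper

In §1 we define centres and compute Swan conductors along them. In §2 we prove the domination theorem. In §3 we construct the canonical centre. Theorem 1 is proved in §4, and the corollaries in §5.

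## 1. Preliminaries

In this section we fix the local setting and extend Kato's conductor to monomial valuations.

### 1.1. Centres

Let $V$ be a smooth $k$-scheme of dimension at most $N$, with an SNCD $D$ and a closed point $P$. Let $O$ be the Henselization of $\mathcal O_{V,P}$, and let $t_1,\dots,t_l$ define the branches of $D$ at $P$. *Coordinates* are elements $x_1,\dots,x_n\in\widehat O$ which complete $t$ to a regular system of parameters. They are *algebraic* if they lie in $O$.

A *centre* is a monomial valuation $w$ on $\operatorname{Frac}\widehat O$, obtained by giving non-negative real weights to some coordinates and to the $t_j$. Other coordinates $x'$ with $w(x'_i)\ge w(x_i)$ define the same centre. Indeed, the substitution is an automorphism which maps each ideal $\{w\ge c\}$ into itself, hence onto itself as $\widehat O$ is Noetherian. The weights are determined by $w$ up to order. We put
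$$A(w)=A\big((w(x_i))_i\big),\qquad \operatorname{cost}(w)=\Big(A(w),\,A\big((w(t_j))_j\big)\Big),$$
and order costs lexicographically.

We expand differential forms in the basis given by $\operatorname{dlog}x_i$ and $\operatorname{dlog}t_j$. The *exponents* of a form $\theta$ are those of its coefficients, and $w(\theta)$ is their least weight. Since $w(df)\ge w(f)$, this depends only on $w$.

The same definitions apply at a geometric point $\xi\colon\operatorname{Spec}\Omega\to\operatorname{Spec}O$, with $\Omega$ algebraically closed. One uses the completed local ring $\widehat O_\xi$ of $V_\Omega$ and the branches of $D$ through $\xi$. The *support* of an algebraic centre $w$ is the zero locus of its variables of positive weight. At each $\xi$ in the support, these variables *induce* a centre. It has the same cost as $w$ and agrees with $w$ on functions and forms over $O$.

**Lemma 1.1.** *Let $\Gamma\subset\mathbb N^{n+l}\setminus\{0\}$ be non-empty. Among the weight vectors with $w(\gamma)\ge1$ for all $\gamma\in\Gamma$, a least cost $\operatorname{cost}(\Gamma)$ is attained, and every minimizer is rational with entries $\le1$. There is no infinite strictly increasing sequence of values $\operatorname{cost}(\Gamma)$ with $n+l\le N$.*

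*Proof.* After fixing the order of the weights, we are minimizing successively two linear forms with positive coefficients on a rational polyhedron. The minimizers form a bounded face. Its vertices are rational and have the same cost, so there is only one. A weight above $1$ can be lowered to $1$.

We may replace $\Gamma$ by the monomial ideal it generates, and $\Gamma'\subset\Gamma$ implies $\operatorname{cost}(\Gamma')\le\operatorname{cost}(\Gamma)$. Monomial ideals admit no infinite antichain [Mac] and no infinite ascending chain. So every infinite sequence of them has a member contained in an earlier one. ∎

### 1.2. The Swan conductor along a centre

For a Witt vector $a$ we put
$$w(a)=\min_i p^iw(a_i),\qquad \omega(a)=F^{m-1}da=\sum_i a_i^{p^i-1}da_i .$$
The sets $\{w\ge c\}$ are subgroups. The map $\omega$ is additive, takes closed values, kills the image of $\varphi$, and satisfies $w(\omega(a))\ge w(a)$. If $a-a'=(\varphi-1)b$, then $p\,w(b)\ge\min(0,w(a),w(a'))$. Hence
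$$w\big(\omega(a)-\omega(a')\big)\ \ge\ \min\big(0,w(a),w(a')\big)/p. \tag{1.1}$$

Let $\chi\in H^1(V\setminus D,\mathbb Z/p^m)$. Let $\operatorname{sw}_w(\chi)$ be the infimum of $\max(0,-w(a))$ over its representatives $a\in W_m(\operatorname{Frac}\widehat O)$. Given coordinates, we call a representative over $\widehat O[1/t]$ *reduced* if each entry is the sum of an element of $\widehat O$ and a series having no exponent in $p\mathbb Z^{n+l}$.

**Lemma 1.2.** *There is a reduced representative $a$, defined over $O[1/t]$ if the coordinates are algebraic. For every centre $w$ in these coordinates,*
$$\operatorname{sw}_w(\chi)=\max(0,-w(a))=\max\big(0,-w(\omega(a))\big).$$
*Every centre induced by $w$ gives the same conductor.*

*Proof.* Using the $p$-basis $(x,t)$, write the first entry of a representative as $g^p+h$, where $h$ has no exponent divisible by $p$. Subtracting $(\varphi-1)[g]$ replaces it by $g+h$. Repeat with $g$. Pole orders are divided by $p$ each time, so eventually $g$ is regular. Then treat the remaining entries in turn.

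Suppose $w(a)<0$. Order monomials by weight, then by degree, then lexicographically. If $w(a_i)<0$, the leading exponent $\alpha_i$ of $a_i$ is not divisible by $p$, so $a_i^{p^i-1}da_i$ has leading exponent $p^i\alpha_i$. These exponents are distinct for distinct $i$. Thus $w(\omega(a))=w(a)$, and (1.1) excludes a representative $a'$ with $w(a')>w(a)$. This last argument also applies to induced centres. ∎

The same argument applies at the generic point of $t_j=0$. So the Swan divisor is at most $R$ exactly when a reduced representative lies in
$$\operatorname{fil}_R=\{a:\ t^Ra_i^{p^i}\text{ is regular for all }i\}.$$
This is the filtration of [Maj, Chapter 2]. For $a\in\operatorname{fil}_R$ we put $\theta(a)=t^R\omega(a)\in\Omega^1(\log D)$. By (1.1), it is independent of $a$ modulo $t^{R-\lfloor R/p\rfloor}$. For $R=R_\chi$ it represents the refined Swan conductor, up to sign [Ka1, §3].

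**Definition 1.3.** A *datum* on $(V,D)$ is one of the following.

* **(a)** A pair $(\chi,R)$, where $R\ge R_\chi$ is a divisor supported on $D$. A point is *singular* if it lies in $\operatorname{supp}R$ and $\theta(a)$ vanishes there. A centre is *admissible* if $w(t^R)-\operatorname{sw}_w(\chi)\ge1$.
* **(b)** An ideal $I$ with nowhere dense zero locus. A point is *singular* if it lies in this locus. A centre is *admissible* if $w(I)\ge1$.

In fixed coordinates, admissibility means that $w(\gamma)\ge1$ for all $\gamma$ in a set $\Gamma$. In case (b), $\Gamma$ consists of the exponents of the elements of $I$. In case (a), it consists of the exponents of $t^R$ and of $\theta(a)$, with $a$ reduced. Equivalently, $w(t^R)\ge1$ and some representative $a\in\operatorname{fil}_R$ has $w(t^Ra_i^{p^i})\ge1$ for all $i$.

We record three facts about case (a).

* **(1.2)** If $w(t^R)\ge2$ and $w(\theta(a))\ge1$ for some $a\in\operatorname{fil}_R$, then $w$ is admissible. Indeed, passing to a reduced representative changes $\theta(a)$ by a form of value at least $(1-1/p)w(t^R)$.
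* **(1.3)** Suppose $t^{-R}\theta$ is closed, $(\alpha,\beta)$ is an exponent of $\theta$, and $p\nmid\alpha_i$. Then $x^\alpha t^\beta$ occurs in the coefficient of $\operatorname{dlog}x_i$. Indeed, the coefficient vector of this monomial is proportional to $(\alpha,\beta-R)\bmod p$.
* **(1.4)** The point $P$ is singular if and only if there is an admissible centre with $A(w)<\lambda_1$. If $P$ is singular, (1.3) allows the weights $w(x_i)=1/2$, $w(t_j)=1$. Conversely, $A(w)<\lambda_1$ forces all $w(x_i)<1$, and then $w(\theta(a))\ge1$ forces $\theta(a)$ to vanish at $P$.

## 2. The domination theorem

In this section we compare monomial valuations at geometric points of $\operatorname{Spec}O$ with monomial valuations at $P$. A bar denotes reduction modulo $(t_1,\dots,t_l)$.

### 2.1. Polydiscs

Let $\xi$ be a geometric point of $\operatorname{Spec}O$, and put $T_j=t_j-t_j(\xi)$. A *polydisc* is a monomial valuation $u$ on $\widehat O_\xi=\Omega[[X_1,\dots,X_n,T_1,\dots,T_l]]$ with non-negative rational weights. We number the $X_i$ so that their weights satisfy $u_1\ge\dots\ge u_n$, and we put
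$$\tau(u)=\sum_{t_j(\xi)\neq0}u(T_j),\qquad A^*(u)=\sum_i\lambda_iu_i+\tau(u).$$

Let $x$ be algebraic coordinates, numbered so that $s_i=u(x_i)$ decreases. Looking at linear parts modulo $T$, one sees that $s_i\le u_i$. We put
$$\eta(u,x)=u(\operatorname{dlog}x_1\wedge\dots\wedge\operatorname{dlog}t_l)=\sum_i(u_i-s_i)+\tau(u).$$
The values of $u$ are discrete, so the minimum $\eta(u)$ over all $x$ is attained. If $\eta(u)=0$, then $\tau(u)=0$ and $u$ is induced by an algebraic centre at $P$.

**Lemma 2.1.** *Let $\eta=\eta(u,x)$, $f\in O$ and $\theta=\sum\theta_i\,dx_i+\sum\theta'_j\operatorname{dlog}t_j\in\Omega^1_O(\log t)$. For derivatives in the variables $x$ we have:*

1. *$u(\partial^\alpha f)\ge u(f)-|\alpha|u_1$ and $u(\theta_i)\ge u(\theta)-u_1$.*
2. *$u(\partial^\alpha f)\ge u(f)-\sum\alpha_i(s_i+2\eta)$, and $u(x_i\theta_i),\,u(\theta'_j)\ge u(\theta)-\eta$.*

*Proof.* Give new variables $h_i$ the weight $u_1$. The substitution $x\mapsto x+h$ fixes $T$ and changes each $X_j$ by an element of $(h)$, so it does not lower values. This gives the first half of (1). The second half follows by writing $\theta$ in terms of $dX$ and $dT$.

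For (2), multiply each variable $X_i,T_j$ by a factor $1+Y_\bullet$. This multiplies each $x_i,t_j$ by a factor $1+y_\bullet$, where $y(Y)$ is a system of power series over the valuation ring of $u$. Its Jacobian determinant $\Delta$ at the origin has value $\eta$. Cramer's rule gives the assertion about $\theta$.

Putting $Y=\Delta Y'$ and $y=\Delta^2y'$, one can solve for $Y'$ as an integral power series in $y'$. The expansion of $f$ in $Y$ has coefficients of value at least $u(f)$. So the coefficient $x^\alpha\partial^\alpha f$ of $y^\alpha$ has value at least $u(f)-2|\alpha|\eta$. ∎

The next lemma replaces a function of arbitrary order by one of prescribed order.

**Lemma 2.2.** *Let $z,y_1,\dots,y_r$ be a regular system of parameters of $O$, let $\nu$ be a polydisc, and let $\kappa=\nu(dz\wedge\operatorname{dlog}y_1\wedge\dots\wedge\operatorname{dlog}y_r)$. Suppose that $h\in O$, that $h(z,0)$ has order $\mu\ge1$, and that $\nu(h)>\mu e$. Then for each $M\ge1$ there is $g\in O$ such that $g(z,0)$ has order $M$ and*
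$$\nu(g)>(M+1)e-\kappa .$$
*The same holds in $O'[z]$, where $O'$ is the Henselization of $k[y]$ at the origin, for the following $\nu$: the Gauss extension of a valuation monomial in $y$ with $\nu(z-G)=\kappa$, where $G\in\operatorname{Frac}O'$.*

*Proof.* In both cases $\nu$ is monomial in a $p$-basis. Hence the Cartier operator on top forms satisfies $\nu(C\omega)\ge\nu(\omega)/p$. For $q=p^s$, write $q(M+1)-1=a\mu+j$ with $0\le j<\mu$, and define $g$ by
$$C^s\big(z^jh^a\,dz\wedge\operatorname{dlog}y\big)=g\,dz\wedge\operatorname{dlog}y.$$
This operation preserves the ring and commutes with setting $y=0$. It sends $z^{q(M+1)-1}$ times a unit to $z^M$ times a unit. Finally, $\nu(g)+\kappa\ge(a\nu(h)+j\nu(z)+\kappa)/q$, and the right side tends to $(M+1)\nu(h)/\mu$ as $s\to\infty$. ∎

### 2.2. Domination

Fix a polydisc $u$, put $\eta=\eta(u)$, and let $c\in(0,\infty]$. Fix a form $\theta\in\Omega^1_O(\log t)$, possibly zero, such that

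* $\theta$ vanishes at $P$,
* $t^{-R}\theta$ is closed for some $R$, and
* $u(\theta)\ge c$.

Let $w$ be a monomial valuation on $\bar O$ in algebraic coordinates, with weights in $[0,\infty]$. We say that $w$ *dominates* if
$$w(\bar f)\ge\min(c,u(f))\ \text{ for all }f\in O,\qquad\text{and}\qquad w(\bar\theta)\ge c .$$
Lemma 2.1(2), applied in coordinates realizing $\eta$, shows that the first condition alone implies
$$w(\bar\theta)\ge c-\eta. \tag{2.1}$$

**Lemma 2.3.** *If $w$ dominates, it still does after every weight exceeding $u_1$ is replaced by $u_1+\eta/p$.*

*Proof.* Let $S$ index these weights, and first replace them by $u_1$ to get $w'$. Write $\alpha_S$ for the part of an exponent $\alpha$ supported on $S$. If $x^\alpha$ occurs in $\bar f$, then $x^{\alpha-\alpha_S}$ occurs in $\partial^{\alpha_S}\bar f$. Lemma 2.1(1) gives $w'(\alpha)\ge\min(c,u(f))$.

Now let $\alpha$ be an exponent of $\bar\theta$. If $\alpha_S=0$, its weight is unchanged. If $p\nmid\alpha_i$ for some $i\in S$, then $x^\alpha$ occurs in $x_i\bar\theta_i$ by (1.3), and $w'(\alpha)\ge c$ by Lemma 2.1(1). Otherwise $|\alpha_S|\ge p$, and the additional $\eta/p$ makes up the deficit in (2.1). ∎

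**Theorem 2.4.** *If $\eta>0$, there is a dominating $w$ with finite weights and*
$$A(w)\le A^*(u)-6^{-n}\eta .$$

*Proof.* We use induction on $n$. The argument needs only $\lambda_i\ge\lambda_{i+1}^6$, $\lambda_{n+1}\ge100^n$ and $p>\lambda_1^2$. So the case $n-1$ is available for the sequence $\lambda_2,\lambda_3,\dots$. If $n=0$, then $\eta=A^*(u)$ and the trivial valuation of $k$ dominates.

Let $n\ge1$. Put $\varepsilon=\lambda_2^{-2}$, $\delta=\varepsilon^2$ and $\Lambda=\lambda_2+\dots+\lambda_n\le2\lambda_2$. Then
$$\lambda_1/p+5\varepsilon\Lambda\le 11/\lambda_2\le6^{-n}. \tag{2.2}$$

Suppose first that $u_1\le4\varepsilon\eta$. Then $\tau(u)\ge\eta-nu_1\ge\eta/2$. The valuation with all weights $\infty$ dominates, and by Lemma 2.3 so does the one with all weights $u_1+\eta/p$. By (2.2), it satisfies $A(w)\le\lambda_1u_1+6^{-n}\eta$, which suffices. From now on we assume
$$r:=4\varepsilon\eta/u_1<1 .$$

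**Step 1: a function whose value is nearly maximal for its order.** Choose $x$ with $\eta(u,x)=\eta$ and $s_1\ge\dots\ge s_n$. Put
$$w_i=\min(s_i+3\eta,\ u_1-\delta\eta).$$
Then $A(w)\le A^*(u)-(\lambda_1\delta-3\Lambda)\eta\le A^*(u)-\eta$. So we may assume that $w$ does not dominate. We claim that there is then an $h\in O$ such that $\mu=\operatorname{ord}\bar h\ge1$ and
$$u(h)>\mu(u_1-2\delta\eta),\qquad \mu(u_1-\delta\eta)<c. \tag{2.3}$$

Take an exponent $\alpha$ at which domination fails. Write $\alpha=\alpha'+\alpha''$, where $\alpha''$ is supported on the indices with $w_i=s_i+3\eta$ and $\alpha'$ on the others. Put $b=|\alpha'|$, so that $b(u_1-\delta\eta)\le w(\alpha)<c$. There are three cases.

* The monomial $x^\alpha$ occurs in $\bar f$ and $w(\alpha)<u(f)$. Then $h=\partial^{\alpha''}f$ has $\operatorname{ord}\bar h\le b$, and $u(h)>b(u_1-\delta\eta)$ by Lemma 2.1(2).
* $\alpha$ is an exponent of $\bar\theta$, and either $\alpha''\ne0$ or $p\mid\alpha$. Let $f$ be a coefficient $x_i\theta_i$ or $\theta_j'$ containing $x^\alpha$, and put $h=\partial^{\alpha''}f$. Then $\operatorname{ord}\bar h\le b$ and
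$$u(h)>b(u_1-\delta\eta)+(|\alpha''|-1)\eta\ge b(u_1-2\delta\eta),$$
because $\alpha''=0$ implies $b\ge p\ge1/\delta$.
* $\alpha=\alpha'$ is an exponent of $\bar\theta$ and $p\nmid\alpha_i$ for some $i$. By (1.3), $h=\theta_i$ has $\operatorname{ord}\bar h\le b-1$. As $\theta$ vanishes at $P$, we have $b\ge2$. Thus $u(h)\ge c-u_1>(b-1)(u_1-2\delta\eta)$.

In each case $u(h)>0$, so $h$ is not a unit. This proves (2.3).

**Step 2: projection.** Put $z=x_1$ and $y_i=x_i+c_ix_1$ for $i\ge2$, with general $c_i\in k$. Then $h$ has order $\mu$ on the $z$-axis, and $\partial_zX_1(\xi)\ne0$. Let $O'\subset O$ be the Henselization of $k[y,t]$, and let $S=\Omega[[y-y(\xi),T]]$.

We can write $X_1=(\text{unit})\cdot Z$ with $Z\in z+S$, and $X_i\equiv Y_i\bmod Z$ with $Y_i\in S$. Since $X_1$ has the largest weight, $u$ is monomial in $Z,Y,T$. So it restricts to a polydisc $v$ for $O'$, with weights $u_2,\dots,u_n$. As $u(y_i)\ge s_i$, we have $\eta(v)\le\eta$.

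Replace $y$ by coordinates realizing $\eta(v)$; this does not change the $z$-axis. Apply Lemma 2.2 with $\kappa=u_1+\eta(v)$. For each $M$ we obtain $g_M\in O$, of order $M$ on the $z$-axis, with
$$u(g_M)>Mu_1-2(M+1)\delta\eta-\eta(v). \tag{2.4}$$
The coordinates $(g_1,y)$ show that $\eta<4\delta\eta+2\eta(v)$. Hence $\eta(v)\ge\eta/3$.

In Steps 3 and 4 we apply the induction hypothesis to $v$, obtaining a valuation $v'$ on $\bar O'$. We shall also find $z^*\in\bar O$ of order one on the $z$-axis such that, on $H=\{z^*=0\}\cong\operatorname{Spec}\bar O'$,
$$v'(\bar f|_H)\ge(1-r)\min(c,u(f))\quad(f\in O),\qquad v'(\bar\theta|_H)\ge(1-r)c. \tag{2.5}$$

This will finish the proof. Indeed, $v'/(1-r)$ together with the weight $\infty$ for $z^*$ dominates. After Lemma 2.3, the weight of $z^*$ is $u_1+\eta/p$ and is the largest. The others are at most $v_i'+ru_1+\eta/p\le v'_i+5\varepsilon\eta$. By (2.2),
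$$A(w)\le A^*(u)-6^{1-n}\eta/3+6^{-n}\eta=A^*(u)-6^{-n}\eta.$$

**Step 3: the case $c\le u_1/\varepsilon$.** By (2.3), $\mu<2/\varepsilon<p$. So $z'=\partial_z^{\mu-1}h$ has order one on the $z$-axis, and
$$u(z')>u_1-2\mu\delta\eta\ge(1-r)u_1 .$$
Near $\xi$, the hypersurface $z'=0$ is given by $Z=G$ with $G\in S$ and $v(G)\ge(1-r)u_1$. Restriction to it sends a function or form of $u$-value $e$ to one of $v$-value at least $(1-r)e$.

Apply the induction hypothesis to $v$, the form $\theta|_{z'=0}$ and the level $(1-r)c$. This gives (2.5) with $z^*=\bar z'$.

**Step 4: the case $c>u_1/\varepsilon$.** Apply the induction hypothesis to $v$ with the zero form and the level $\infty$. Put $M=\lceil1/\delta\rceil<p$ and $\sigma=\varepsilon r=4\delta\eta/u_1$. Let $Q\in O'[z]$ be the Weierstrass polynomial of $g_M$. By (2.4),
$$u(Q)\ge M(1-\sigma)u_1 .$$

Let $\operatorname{Nm}$ be the norm from $O/(Q)$ to $O'$. We claim that
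$$v(\operatorname{Nm}f)\ge M(1-\sigma)\,u(f). \tag{2.6}$$
After base change to $S$, the factors of $O/(Q)$ away from $\xi$ contribute non-negative values. For the factor at $\xi$, let $\zeta_i$ be the roots of $Q$ in the variable $Z$. Then $u(Q)=\sum\min(u_1,v(\zeta_i))$. If $f=\sum f_jZ^j$, then $v(f_j)\ge\max(0,u(f)-ju_1)$. Therefore $v(f(\zeta_i))\ge u(f)\min(u_1,v(\zeta_i))/u_1$, and (2.6) follows by summing.

Extend $v'$ to an algebraic closure of $K'=\operatorname{Frac}\bar O'$, and let $G_1,\dots,G_M$ be the roots of $\bar Q$. By (2.6) and domination, $\sum_iv'(\bar f(G_i))\ge M(1-\sigma)u(f)$. Consequently there is one root $G$ with
$$v'(\bar f(G))\ge(1-\sigma)u(f)\quad\text{for all }f\in O. \tag{2.7}$$
Otherwise choose a counterexample for each root, and raise these to powers having the same $u$-value. A general $k$-linear combination of them contradicts the preceding inequality.

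It remains to approximate $G$ by a regular function. Put $\rho=(1-\sigma)u_1$ and $\rho'=(1-3\sigma)\rho$. Applying (2.7) and Lemma 2.1(1) to the derivatives $\partial_z^jQ$, we get
$$\sum_i\min\big(\rho,\,v'(G-G_i)\big)=\min_j\Big(v'\big(\partial_z^j\bar Q(G)\big)+j\rho\Big)\ge M(1-\sigma)\rho .$$
So the disc $v'(z-G)\ge\rho'$ contains more than half of the roots. It is therefore stable under the decomposition group of $v'$. As $M<p$, the roots are separable over $K'$, and the mean of those in the disc is defined. This mean lies in the disc and in the Henselization of $(K',v')$. Since $K'$ is dense in its Henselization, the disc has a $K'$-point.

The Gauss valuation $\nu$ of this disc satisfies $\nu(\bar Q)\ge M(1-\sigma)\rho'$. The second form of Lemma 2.2 now gives $z^*\in\bar O'[z]$, of order one on the $z$-axis, with
$$\nu(z^*)\ge(1-3\sigma)\rho'\ge(1-7\sigma)u_1 .$$
Write $z^*=(\text{unit})(z-G^*)$ with $G^*\in\bar O'$. Then $v'(G-G^*)\ge(1-7\sigma)u_1$. Taylor expansion at $G$, together with (2.7) and Lemma 2.1(1), yields
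$$v'(\bar f|_H)\ge(1-7\sigma)u(f).$$
By (2.1), $v'(\bar\theta|_H)\ge(1-7\sigma)(c-\eta)$. Since $\eta/c\le r/4$ and $7\sigma\le r/2$, we obtain (2.5). ∎

## 3. The canonical centre

In this section we fix a datum and a singular point $P$. We shall show that there is a unique admissible centre of least cost at $P$, and that blowing it up increases this cost.

### 3.1. Specialization

**Proposition 3.1.** *Let $u$ be an admissible centre with rational weights at a geometric point $\xi$ of $\operatorname{Spec}O$. Then either there is an admissible algebraic centre $w$ at $P$ with $A(w)<A(u)$, or $u$ is induced by an admissible algebraic centre at $P$.*

*Proof.* We first turn $u$ into a polydisc, introducing one at a time the variables $T=t_i-t_i(\xi)$ with $t_i(\xi)\ne0$. Among the remaining coordinates $X_1,X_2,\dots$, ordered by decreasing weight, let $X_j$ be the last one occurring in the linear part of $T$. Replace $X_j$ by $T$, with weight $u_j$. Raise the weights of the other $X_i$ to at least $u_j/2$, and those of the boundary variables and earlier $T$'s to at least $u_j$.

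The new value of $X_j$ is at least $u_j$, so no value on $\widehat O_\xi$ decreases. If $u_j=0$, the valuation is unchanged. If $u_j>0$, let $h$ be the last index with $u_h>u_j/2$. In the sorted list of weights of the $X_i$, the entries in positions $j,\dots,h$ do not increase, and their sum drops by at least $u_j/2$. Later entries increase by at most $u_j/2$. So $A^*$, formed with the $T$'s introduced so far, drops by at least $(\lambda_h-2\lambda_{h+1})u_j/2-Nu_j>0$.

We have obtained a polydisc, again denoted $u$. Its $A^*$ is at most the original $A(u)$, and it is the original centre if $\tau(u)=0$. Assume that the first alternative fails. By Lemma 1.2, it is enough to show that $\eta(u)=0$.

For an ideal, this follows from Theorem 2.4 with $c=1$ and $\theta=0$, on giving the $t_j$ weight $1$.

For a pair $(\chi,R)$ and an integer $e\ge0$, obtain $u^{(e)}$ from $u$ by multiplying the weights of the $t_j$ vanishing at $\xi$ by $1+2^{-e}$. Put $r_e=u^{(e)}(t^R)-1\ge2^{-e}$. By admissibility, there is a representative $a'$ at $\xi$ with $u^{(e)}(a')\ge-r_e$. We prove $\eta(u^{(e)})=0$ by induction on $e$.

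It suffices to find $a\in\operatorname{fil}_R$ over $O$ with $u^{(e)}(a)\ge-2r_e$. For then (1.1) gives $u^{(e)}(\theta(a))\ge1$. If $\eta(u^{(e)})$ were positive, we could apply Theorem 2.4 with $c=1$ and give the $t_j$ weight $2$. By (1.2), this would yield the first alternative.

For $e=0$, any $a\in\operatorname{fil}_R$ will do, since $r_0\ge1$. For $e\ge1$, the polydisc $u^{(e-1)}$ is induced by an admissible algebraic centre. Take $a$ reduced in its coordinates. On $\widehat O_\xi$ we have $u^{(e)}\ge(1-2^{-e})u^{(e-1)}$. Thus $u^{(e)}(t^Ra_i^{p^i})\ge1-2^{-e}$, which gives $u^{(e)}(a)\ge-2r_e$.

Finally, $\eta(u^{(e)})=0$ implies $\eta(u)\le2^{-e}\sum u_i$. As $e$ is arbitrary, $\eta(u)=0$. ∎

### 3.2. Existence

**Lemma 3.2.** *Let $P_\nu\in V$ be closed points. Fix an ultrafilter for which every neighbourhood of $P$ contains almost all $P_\nu$. Let $u_\nu$ be admissible centres at $P_\nu$ with weights at most $1$. Then there is an admissible centre, at a geometric point $\xi$ of $\operatorname{Spec}O$, whose weights are the limits of those of $u_\nu$. A closed subset of $V$ containing the image of $\xi$ contains almost all $P_\nu$.*

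*Proof.* Shrink $V$ to be affine with étale coordinates. Let $\Omega$ be the ultrapower of $k$, and lift the point $(P_\nu)\in V(\Omega)$ to a point $\xi$ of $\operatorname{Spec}O$. Taking Taylor coefficients gives a homomorphism $\prod\widehat O_{P_\nu}\to\widehat O_\xi$. It sends the coordinates of the $u_\nu$ to coordinates at $\xi$.

In case (a), fix a representative $a$ on $V\setminus D$. The representatives witnessing admissibility have the form $a+(\varphi-1)b_\nu$ with uniformly bounded poles, so they define a representative at $\xi$. In both cases, an exponent of limit weight $<1$ has weight $<1$ for almost all $\nu$. Its coefficient in the relevant series therefore vanishes. ∎

**Proposition 3.3.** *The least cost $\operatorname{inv}(P)$ of an admissible centre at $P$ is attained. Every admissible centre $u$ at a geometric point of $\operatorname{Spec}O$ has cost at least $\operatorname{inv}(P)$. If equality holds, $u$ is induced by an admissible algebraic centre at $P$.*

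*Proof.* Apply Lemma 3.2 to a sequence of centres at $P$ minimizing $A$. By Lemma 1.1 and Proposition 3.1, the infimum of $A$ is attained. Repeat this among the centres attaining it, minimizing the second entry of the cost. The first alternative of Proposition 3.1 is now excluded, so the least cost is attained. The other assertions follow from Lemma 1.1 and Proposition 3.1 in the same way. ∎

We call admissible centres of cost $\operatorname{inv}(P)$ *optimal*. They are rational and algebraic. At non-singular points we put $\operatorname{inv}=\infty$.

**Lemma 3.4.** *The function $\operatorname{inv}$ is compatible with smooth pull-back between schemes of dimension at most $N$.*

*Proof.* Singular points correspond, and admissible centres pull back with the same cost. Conversely, take an admissible centre on the source. Choose as many of its coordinates as the relative dimension, with independent differentials along the fibre. Their zero locus is a formal section. The remaining variables define an admissible centre on it, of no greater cost. ∎

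### 3.3. Uniqueness and improvement

Let $\dim V\le N-1$, and let $w$ be optimal at $P$. Pass to an étale neighbourhood on which $w$ is defined and admissible along its support. Let $q$ be the least common denominator of its weights, and put
$$B=\operatorname{Spec}\mathcal O_V[s,x',t'],\qquad x_i'=x_is^{-qw(x_i)},\quad t'_j=t_js^{-qw(t_j)} .$$
This is smooth, with the SNCD $s\prod t'_j=0$. It carries a $\mathbb G_m$-action in which $s$ has degree $-1$.

The *transform* of the datum is $(\chi,\ R|_B-q\operatorname{div}s)$, respectively $s^{-q}I$. It is a datum because $w$ is admissible. Let $b$ be the point $s=x'=t'=0$ over $P$. Giving $x',t'$ the weights of $x,t$, and $s$ the weight $0$, we get an admissible centre $w'$ at $b$. In particular $b$ is singular, by (1.4) in case (a).

**Proposition 3.5.** *The centre $w'$ is the only optimal centre at $b$, and $w$ is the only optimal centre at $P$.*

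*Proof.* Let $u$ be optimal at $b$. By Proposition 3.3, its translate by the geometric generic point of $\mathbb G_m$ is defined over $k$. Working modulo powers of the maximal ideal, we conclude that the ideals $\{u\ge c\}$ are $\mathbb G_m$-stable. So $u$ has homogeneous coordinates $X_i$.

After renumbering, $X_i$ has the degree of $x_i'$. Then $X_i=\tilde x_is^{-qw(x_i)}$, where the $\tilde x_i$ are coordinates at $P$ defining $w$. Let $\Gamma$ be the set of exponents attached to $\tilde x$. A reduced representative remains reduced in the variables $X,t',s$. Hence the admissibility of $u$ reads
$$u(\gamma)+q\,u(s)\,(w(\gamma)-1)\ge1\qquad(\gamma\in\Gamma).$$
With $e=1+q\,u(s)$, it follows that $(u+ew)/(1+e)$ is an admissible weight vector for $(\tilde x,t)$.

We have $A(u)\le A(w)$. By convexity and the optimality of $w$, the vectors $u$, $w$ and this convex combination have the same $A$. Being rational, they have the same $\tilde x$-weights up to order. By strict convexity of the Euclidean norm, the $\tilde x$-weights of $u$ and $w$ coincide. The same reasoning for the second entry of the cost shows that the $t$-weights coincide and that $u(s)=0$. Thus $u=w'$.

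Let $w_1$ be optimal at $P$. The locus $s\ne0$ of $B$ is $V\times\mathbb G_m$. Pull $w_1$ back to the geometric generic point of $P\times\mathbb G_m$, which specializes to $b$. Its cost is $\operatorname{inv}(b)$, so it is induced by $w'$. Hence $w_1=w$. ∎

**Proposition 3.6.**

1. *Near $P$ we have $\operatorname{inv}\ge\operatorname{inv}(P)$, with equality exactly on the support of $w$.*
2. *At each closed point of $B$ over $P$ with $s=0$, outside the support of $w'$, we have $\operatorname{inv}>\operatorname{inv}(P)$.*

*Proof.* On the support $Z$ of $w$ we have $\operatorname{inv}\le\operatorname{inv}(P)$. If (1) fails, there are points $P_\nu$ as in Lemma 3.2 of one of two kinds. Let $u$, at $\xi$, be the limit of optimal centres at the $P_\nu$.

Either $\operatorname{inv}(P_\nu)<\operatorname{inv}(P)$ for almost all $\nu$. The ascending chain condition of Lemma 1.1, for the costs and for their first entries, then gives $\operatorname{cost}(u)<\operatorname{inv}(P)$. This contradicts Proposition 3.3.

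Or $\operatorname{inv}(P_\nu)=\operatorname{inv}(P)$ and $P_\nu\notin Z$ for almost all $\nu$. Then $u$ is induced by the unique optimal centre $w$. So $\xi$ maps to $Z$, again a contradiction.

This argument used only uniqueness at $P$, so it applies equally at $b$. The function $\operatorname{inv}$ on $B$ is $\mathbb G_m$-invariant, and the orbit of each point in (2) has $b$ in its closure. This proves (2). ∎

## 4. Proof of the main theorem

We now take $N=3d+1$. We first make $\chi$ clean on a stack, and then remove the stabilizers.

### 4.1. Weighted blow-ups

By an *orbifold* we mean a smooth $d$-dimensional algebraic stack of finite type over $k$, with finite inertia and diagonalizable stabilizers, which is generically a scheme. It is equipped with an SNCD.

Étale locally on its coarse space, an orbifold has an étale stabilizer preserving map to $[\mathbb A^d/G]$. Here $G\subset\mathbb G_m^d$ is a finite subgroup scheme, and the boundary comes from coordinate hyperplanes [Be, §5]. Since $(\mathbb A^d\times\mathbb G_m^d)/G$ is a smooth chart of this quotient, an orbifold has a smooth atlas of dimension $2d$. Data and singular points are defined on charts.

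**Theorem 4.1.** *For a datum on an orbifold $\mathcal X$, there is a canonical finite sequence of weighted blow-ups, each centred in the singular locus, after which the transformed datum has no singular point. It commutes with étale pull-back, up to empty steps.*

*Proof.* By Lemma 3.4, $\operatorname{inv}$ is defined on the closed points of $\mathcal X$. By Proposition 3.6(1) and quasi-compactness, it attains its minimum. If this minimum is finite, it is attained on a smooth closed substack, which is locally the support of an optimal centre $w$.

The ideals $\{w\ge e/q\}$ descend to $\mathcal X$ by Proposition 3.5, applied to fibre products of charts, which have dimension $3d$. Let $\mathcal X'$ be the stack-theoretic Proj of their direct sum over $e\ge0$. Over a chart it is $[B_+/\mathbb G_m]$, where $B_+$ is the complement in $B$ of the support of $w'$. Thus $\mathcal X'$ is an orbifold carrying the transformed datum. Its boundary consists of the old boundary and the exceptional divisor.

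The fibre product of $B_+$ with a $2d$-dimensional chart of $\mathcal X'$ has dimension $N$. So $\operatorname{inv}$ on $\mathcal X'$ can be computed on $B_+$. By Proposition 3.6(2), its minimum is strictly larger than on $\mathcal X$. By Lemma 1.1, the process stops. ∎

### 4.2. Removing the stabilizers

We use the following theorem of Bergh [Be, Theorem 1.2]. An orbifold with ordered smooth boundary components admits a sequence of blow-ups and root constructions after which the coarse space is smooth and the boundary maps to an SNCD on it. The blow-ups have smooth centres in normal crossing with the boundary, and the roots are taken along boundary components. The sequence is functorial for base change and for smooth stabilizer preserving maps. It does nothing over the locus where the orbifold is a scheme.

*Proof of Theorem 1.* The prime-to-$p$ part of $\chi$ does not affect cleanness, so we assume $\chi\in H^1(X\setminus D,\mathbb Z/p^m)$. All centres below are canonical, hence Galois stable. We may therefore assume that $k$ is algebraically closed.

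Apply Theorem 4.1 to $(\chi,R_\chi)$. We obtain an orbifold $\mathcal X$ with a datum $(\chi,R)$ having no singular point. Let $\pi\colon\mathcal X\to\bar X$ be its coarse space, and put
$$J=\pi_*\mathcal O(R),\qquad I=J\cdot\mathcal O(-R)\subset\mathcal O_{\mathcal X}.$$
Here $J$ is a fractional ideal containing $1$, and $I$ is the unit ideal wherever $\mathcal X$ is a scheme.

Apply Theorem 4.1 to $I$, then apply Bergh's theorem, and let $Y$ be the resulting coarse space. Each step is projective on coarse spaces and trivial over the clean locus of $X$. This gives (1) and (2). The ideal generated by $J$ is invertible on the final stack, where it is locally generated by a section of $J$. Hence $J\mathcal O_Y=\mathcal O_Y(S)$ for an effective divisor $S$ supported on $E$.

We prove that $(\chi,S)$ is a datum with no singular point. This implies $S=R_\chi$ on $Y$, and gives (3).

The assertion is étale local on $\bar X$, and is clear away from the image of $\operatorname{supp}R$. Put $T=\mathbb G_m^d$ and $W_0=(\mathbb A^d\times T)/G$, which is the product of $\mathbb A^d$ and a torus. We may assume that $\bar X$ is affine and étale over $\mathbb A^d/G$, and that $\mathcal X=[W/T]$ with $W=W_0\times_{\mathbb A^d/G}\bar X$.

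*An invariant representative.* Choose a representative $a$ of $\chi$ on the affine complement of the boundary in $\bar X$. Étale locally on any chart there is a $b$ with $a-(\varphi-1)b\in\operatorname{fil}_R$. This $b$ is unique modulo $\operatorname{fil}_{\lfloor R/p\rfloor}$. The latter sheaf is an iterated extension of line bundles [Maj, Chapter 2]. These have no higher cohomology on a tame stack with affine coarse space, so $b$ can be chosen globally. We may thus assume $a_i^{p^i}\in J$ for all $i$. Then $a\in\operatorname{fil}_S$ on $Y$.

*Invariant vector fields.* Since $(\chi,R)$ has no singular point, after shrinking $\bar X$ the map
$$\omega(a)\colon T_W(-\log)\longrightarrow\mathcal O_W(R)$$
is surjective. Let $\Theta$ be the module of $T$-invariant logarithmic vector fields on $W$. Taking $T$-invariants is exact, so $\omega(a)(\Theta)=J$.

The module $\Theta$ is generated by vector fields on $W_0$ of two kinds. The first kind lie in the Lie algebra of the dense torus of $W_0$. The second have the form $g\,\partial/\partial x_i$, where $x_i$ is a non-boundary coordinate and $g$ is a monomial of the same $T$-weight not involving $x_i$. Each is tangent to an action of a torus or of $\mathbb G_a$ on $W_0$ which commutes with $T$ and preserves every boundary component.

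Perform the last two modifications on $[W_0/T]$, and let $Y_0$ be the resulting coarse space. By étale compatibility, $Y$ is the pull-back of $Y_0$. The actions just described preserve $I$. They therefore preserve the canonical centres of Theorem 4.1, and they preserve Bergh's centres by functoriality. So they lift to $Y_0$ and preserve its boundary.

It follows that the elements of $\Theta$ induce sections of $T_Y(-\log E)$. Therefore
$$\omega(a)\big(T_Y(-\log E)\big)\supset J\mathcal O_Y=\mathcal O_Y(S).$$
Thus $\omega(a)$ is a nowhere vanishing section of $\Omega^1_Y(\log E)(S)$, as required. ∎

## 5. Applications

In this section we deduce the two corollaries stated in the introduction.

*Proof of Corollary 2.* By general projection, embed $U$ as a locally closed subvariety of $\mathbb P=\mathbb P^{2d+1}$. Let $Z=\bar U\setminus U$. We use Theorem 4.1 in dimension $2d+1$. Applied to the ideal of $Z$, it gives an orbifold containing $\mathbb P\setminus Z$ as the complement of its boundary.

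Apply it again, to the ideal of the closure of $U$. At a point of $U$, the optimal centre gives weight $1$ to local equations of $U$ and weight $0$ to the other coordinates. Consider the first step whose centre meets $U$. The closure of $U$ is then a connected component of the support of that centre. So it is an orbifold in which the complement of $U$ is an SNCD.

Bergh's theorem turns this orbifold into a smooth projective compactification of $U$ whose boundary is an SNCD. Now apply Theorem 1. ∎

*Proof of Corollary 3.* By Corollary 2, we may choose $(Y,E)$ on which $\mathcal F$ is clean. Abbes and Saito [AS1, §4.2] show that, for a clean rank one sheaf, the characteristic class differs from that of the constant sheaf by Kato's zero-cycle. Taking degrees gives
$$\chi_c(U,\mathcal F)=(-1)^d\sum_{i=0}^d\deg\Big(c_{d-i}\big(\Omega^1_Y(\log E)\big)\cdot R^i\Big).$$
The sum is the degree of $c_d(\Omega^1_Y(\log E)(R))$. ∎

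## References

[AS1] A. Abbes, T. Saito, *The characteristic class and ramification of an $\ell$-adic étale sheaf*, Invent. Math. 168 (2007).

[AS2] A. Abbes, T. Saito, *Ramification and cleanliness*, Tohoku Math. J. 63 (2011).

[AdJ] D. Abramovich, A. J. de Jong, *Smoothness, semistability, and toroidal geometry*, J. Algebraic Geom. 6 (1997).

[AQS] D. Abramovich, M. H. Quek, B. Schober, *Torus actions, weighted blow-ups, and desingularization of plane curves*, arXiv:2507.01232.

[ATW] D. Abramovich, M. Temkin, J. Włodarczyk, *Functorial embedded resolution via weighted blowings up*, Algebra Number Theory 18 (2024).

[Be] D. Bergh, *Functorial destackification of tame stacks with abelian stabilisers*, Compos. Math. 153 (2017); arXiv:1409.5713.

[BMS] M. Blickle, M. Mustață, K. Smith, *Discreteness and rationality of $F$-thresholds*, Michigan Math. J. 57 (2008).

[Bra] M. Brais, *Streamlining resolution of singularities with weighted blow-ups*, arXiv:2512.01859.

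[Bry] J.-L. Brylinski, *Théorie du corps de classes de Kato et revêtements abéliens de surfaces*, Ann. Inst. Fourier 33 (1983).

[Gi] J. Giraud, *Forme normale d'une fonction sur une surface de caractéristique positive*, Bull. Soc. Math. France 111 (1983).

[JS] *Resolution of singularities in large characteristic*, in: Report on the first Jane Street Math+AI Workshop, arXiv:2612.50916.

[Ka1] K. Kato, *Swan conductors for characters of degree one in the imperfect residue field case*, Contemp. Math. 83 (1989).

[Ka2] K. Kato, *Class field theory, $\mathcal D$-modules, and ramification on higher dimensional schemes, Part I*, Amer. J. Math. 116 (1994).

[Ke] G. Kempf, *Instability in invariant theory*, Ann. of Math. 108 (1978).

[KM] A. Krishna, S. Majumder, *Kato's ramification filtration via de Rham–Witt complex and applications*, arXiv:2601.12177.

[Mac] D. Maclagan, *Antichains of monomial ideals are finite*, Proc. Amer. Math. Soc. 129 (2001).

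[Maj] S. Majumder, *On Kato's ramification filtration*, Ph.D. thesis, TIFR (2024); arXiv version, January 2025.

[McQ] M. McQuillan, *Very functorial, very fast, and very easy resolution of singularities*, Geom. Funct. Anal. 30 (2020).

[Va] A. N. Varchenko, *Newton polyhedra and estimation of oscillating integrals*, Funct. Anal. Appl. 10 (1976).

[Wł] J. Włodarczyk, *Functorial resolution by torus actions*, arXiv:2203.03090.

[Ya] Y. Yatagawa, *Singular support and characteristic cycle of a rank one sheaf in codimension two*, arXiv:2206.02989.
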